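\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{TheoremLetter}{Theorem}
\renewcommand{\theTheoremLetter}{\Alph{TheoremLetter}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Weak-type bounds for the triangular Hilbert transform]{Weighted weak-type bounds for the triangular Hilbert transform}
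\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the triangular Hilbert transform maps $L^q(\R^2)\times L^{q'}(\R^2)$ into $L^{1,\infty}(\R^2)$ for every $1<q<\infty$, which is the exact range on this endpoint line. The result follows from a sparse form domination in which the averages of the two inputs are replaced by a single $L^1$ average of a directional bilinear maximal function. We deduce weighted weak-type bounds, with the weight acting either as a measure or as a multiplier.
\end{abstract}

\maketitle

\section{Introduction}

The triangular Hilbert transform
\begin{equation}\label{eq:T}
T(f,g)(u,v):=\int_{\R}f(u+t,v)\,g(u,v+t)\,\frac{\mathrm{d}t}{t}
\end{equation}
contains several classical operators. If $f$ and $g$ depend only on $\beta_1u+\beta_2v$, then it reduces to the bilinear Hilbert transform
\[
B_\beta(\phi,\psi)(x):=\int_\R\phi(x+\beta_1t)\,\psi(x+\beta_2t)\,\frac{\mathrm{d}t}{t},
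\]
and another choice of inputs gives Carleson's operator, see \cite{KTZ15}. As $B_{(1,1)}(\phi,\psi)$ is the Hilbert transform of $\phi\psi$, the strong-type bound
\begin{equation}\label{eq:strong}
\|T(f,g)\|_{L^p(\R^2)}\lesssim\|f\|_{L^{p_1}(\R^2)}\|g\|_{L^{p_2}(\R^2)},\qquad \tfrac1p=\tfrac1{p_1}+\tfrac1{p_2},
\end{equation}
requires $p>1$. Its natural substitute at $p=1$ is the weak-type bound
\begin{equation}\label{eq:weak}
\|T(f,g)\|_{L^{1,\infty}(\R^2)}\lesssim\|f\|_{L^{q}(\R^2)}\|g\|_{L^{q'}(\R^2)}.
\end{equation}

Lacey and Thiele \cite{LT97} obtained the first bounds for $B_\beta$, and Thiele \cite{Th02} proved that $B_\beta$ maps $L^2\times L^2$ into $L^{1,\infty}$ uniformly in $\beta$. For general inputs, the known bounds on $T$ long depended on the number of scales, see \cite{Zo17,DKT19}. This dependence was recently removed in \cite{OAI26a}, where \eqref{eq:strong} is proved for $p_1=p_2=3$, even for the maximal truncations; a dyadic model is treated in \cite{OAI26b}. We know of no published estimate for $T$ on the line $p=1$.

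Endpoint bounds for multilinear singular integrals are now usually derived from sparse domination. Nieraeth, Stockdale, and Sweeting \cite{NSS24} showed that a bound by the forms
\begin{equation}\label{eq:classical}
\sum_{Q\in\mc S}\avg{f}_{r_1,Q}\avg{g}_{r_2,Q}\avg{h}_{s,Q}|Q|
\end{equation}
with $r_1=r_2=s=1$ yields weighted weak-type inequalities, both for the weight as a measure and for the weight as a multiplier. The bilinear Hilbert transform satisfies such bounds for larger exponents by \cite{CDO18}. For $T$, however, they fail whenever $\frac1{r_1}+\frac1{r_2}>1$, because the inputs may concentrate near a line $u+v=\text{const}$; see Appendix~\ref{app}. Hence no open range of exponents in \eqref{eq:classical} reaches \eqref{eq:weak}.

\vspace{.05in}
\emph{We prove \eqref{eq:weak} for all $1<q<\infty$, together with its weighted forms. To do so, we dominate $T$ by sparse forms that treat each line $u+v=\text{const}$ separately. The main new tools are a square function estimate for kernels with bounded row and column sums and a decomposition of the rows and columns of a kernel by stopping times.}
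\vspace{.05in}

From now on, the integral in \eqref{eq:T} is restricted to $\rho_0<|t|<\rho_1$, where $0<\rho_0<\rho_1<\infty$ are fixed. No constant depends on $\rho_0$ or $\rho_1$, so all of our bounds pass to the principal value for $f,g\in C_c^\infty(\R^2)$.

\begin{TheoremLetter}\label{thm:A}
If $1<q<\infty$, then \eqref{eq:weak} holds for all $f\in L^q(\R^2)$ and $g\in L^{q'}(\R^2)$.
\end{TheoremLetter}

The bound is false for $q\in\{1,\infty\}$, and there is no weak-type bound with $p<1$, see Appendix~\ref{app}. Taking $f$ and $g$ to depend on $\beta_1u+\beta_2v$ only, with a long cutoff in the orthogonal direction, we find that
\[
\sup_\beta\|B_\beta\|_{L^q(\R)\times L^{q'}(\R)\to L^{1,\infty}(\R)}<\infty,\qquad 1<q<\infty.
\]
The case $q=2$ is the theorem of \cite{Th02}.

We call $(r_1,r_2,s)$ \emph{admissible} if
\[
r_1,r_2\in(1,2],\qquad s\in(2,\infty),\qquad\text{and}\qquad \tfrac1{r_1}+\tfrac1{r_2}+\tfrac1s<\tfrac32.
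\]
The bilinear maximal operator along the lines $u+v=\text{const}$ is
\[
M_{\vec r}(f,g)(u,v):=\sup_{I\ni0}\,\avg{f(u+\cdot\,,v-\cdot)}_{r_1,I}\avg{g(u+\cdot\,,v-\cdot)}_{r_2,I},
\]
where $I$ runs over intervals.

\begin{TheoremLetter}\label{thm:B}
If $(r_1,r_2,s)$ is admissible, then
\[
\int_{\R^2}|T(f,g)||h|\lesssim\sup_{\mc S}\sum_{Q\in\mc S}\big\langle M_{\vec r}(f\ind_Q,g\ind_Q)\big\rangle_{1,Q}\avg{h}_{s,Q}|Q|
\]
for all $f,g,h\in L^\infty_0(\R^2)$, where the supremum is over sparse collections of squares.
\end{TheoremLetter}

The exponent $1$ in the first average is what gives the endpoint. If $1<q<\infty$ and $\max(q,q')<s<\infty$, then there is an admissible triple $(r_1,r_2,s)$ with $r_1<q$ and $r_2<q'$. Thus, by H\"older's inequality and the maximal theorem, Theorem~\ref{thm:B} contains the domination by \eqref{eq:classical} with exponents $(q,q',s)$, which lie on the boundary of the forbidden region.

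\begin{TheoremLetter}\label{thm:C}
Let $1<q<\infty$ and let $(r_1,r_2,s)$ be admissible with $r_1<q$ and $r_2<q'$. Let $w_1,w_2$ be positive measurable functions on $\R^2$ and put $w:=w_1w_2$. Suppose that $w^s\in A_1(\R^2)$ and
\begin{equation}\label{eq:Ap}
\esssup_{\ell}\,\sup_{I\subseteq\ell}\,\avg{w}_{1,I}\avg{w_1^{-1}}_{(\frac1{r_1}-\frac1q)^{-1},I}\avg{w_2^{-1}}_{(\frac1{r_2}-\frac1{q'})^{-1},I}<\infty,
\end{equation}
where $\ell$ runs over the lines $u+v=\text{const}$ and $I$ over segments. Then
\[
\|T(f,g)\|_{L^{1,\infty}(\R^2,w)}+\|T(f,g)w\|_{L^{1,\infty}(\R^2)}\lesssim_{\vec w}\|fw_1\|_{L^q(\R^2)}\|gw_2\|_{L^{q'}(\R^2)}
\]
for all $f,g\in L_0^\infty(\R^2)$.
\end{TheoremLetter}

Condition \eqref{eq:Ap} is the limited range multilinear Muckenhoupt condition of \cite{CDO18,Ni19}, imposed on each line separately. Only the product $w$ needs any regularity across the lines.

\begin{remark}
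We do not treat the maximal truncations of $T$, and we do not know whether the number $\frac32$ in the definition of admissibility can be increased.
\end{remark}

Our proof builds on \cite{OAI26a}. That paper attaches a matrix energy to each vertex of the triangle, bounds a cyclic trace by the second derivatives of these energies, and sums the jumps of the energies when the matrices change with the scale. Energy telescoping for entangled forms goes back to \cite{Ko12}, and its localization to trees appears in \cite{Du17}. Our Proposition~\ref{prop:HS} is a variant of the argument of \cite{OAI26a} with a different energy and Haar windows. By itself, it requires $L^2$ averages of all three functions. The new estimate is Proposition~\ref{prop:Schur}, in which one kernel is essentially controlled by $L^1$ norms. It is proved for arbitrary measures on the vertices, and this allows us to run a separate stopping time argument on every line. A fiberwise decomposition was used for the twisted paraproduct in \cite{Be12}.

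Section~\ref{sec:prelim} fixes notation and contains some elementary lemmata. Section~\ref{sec:trace} proves the two trace estimates, and Section~\ref{sec:B} derives Theorem~\ref{thm:B} from them. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Section~\ref{sec:AC}. Examples are given in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Implicit constants may depend on the exponents, on $\varepsilon$, and on the implicit constants in the hypotheses of the statement at hand.
\begin{itemize}[leftmargin=20pt]
\item $\avg{f}_{r,Q}:=(\frac1{|Q|}\int_Q|f|^r)^{1/r}$, and $M$ is the uncentered Hardy--Littlewood maximal operator; a superscript $\mu$ indicates that averages are taken with respect to $\mu$;
\item $L_0^\infty$ consists of the bounded functions with compact support;
\item A collection $\mc S$ of squares is sparse if there are disjoint sets $E_Q\subseteq Q$, $Q\in\mc S$, with $|E_Q|\geq\eta|Q|$, where $\eta>0$ is a small absolute constant;
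\item $\|A\|$ and $\|A\|_2$ are the operator norm and the Hilbert--Schmidt norm of $A$;
\item $t_j:=2^{-j}$, and $\widetilde I$ is the concentric dilate of an interval $I$ by the factor $100$;
\item $\chi_t:=t^{-1}\ind_{[-t/2,t/2]}$, $\kappa_t:=\sgn(\cdot)\chi_t$, and $\theta_t:=\chi_t*\chi_t$.
\end{itemize}

\subsection{Dyadic analysis}\label{sub:dyadic}
Let $\phi_1,\phi_2\geq0$ be locally integrable on $\R$. The \emph{children} of a dyadic interval $I$ are the maximal dyadic intervals $I'\subsetneq I$ such that $\avg{\phi_i}_{1,\widetilde{I'}}>K\avg{\phi_i}_{1,\widetilde I}$ for some $i$. We fix an absolute constant $K$ so large that the children cover at most half of $I$. The \emph{stopping family} $\mc F$ consists of the dyadic unit intervals in $[-20,20)$, their children, the children of those, and so on.

For $I\in\mc F$ and $j\geq0$, let $U_j(I)$ be empty if $|I|<t_j$, and otherwise let it be $I$ with its children of length at least $t_j$ removed. Let $U_j^+(I)$ be the $2t_j$-neighborhood of $U_j(I)$. For $a\in[0,1)$, we call $I$
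\begin{itemize}[leftmargin=20pt]
\item \emph{active} at $(j,a)$ if $U_j(I)$ meets $[a-10t_j,a+10t_j]$;
\item \emph{unstable} at $(j,a)$ if $a$ is within $20t_j$ of an endpoint of an interval of length at least $t_{j+1}$ that is either $I$ or a child of $I$.
\end{itemize}

\begin{lemma}\label{lem:stop}
Let $\Psi\geq0$, let $0\leq c_I\leq\inf_I\Psi$ for $I\in\mc F$, and put $I_{j,a}:=[a-8t_j,a+8t_j]$.
\begin{enumerate}[(i)]
\item For each $j$, the sets $U_j(I)$ partition $[-20,20)$. Moreover, $\sum_Ic_I|I|\leq2\int_{-20}^{20}\Psi$.
\item If $I$ is active at $(j,a)$, then $\avg{\phi_i}_{1,I_{j,a}}\lesssim\avg{\phi_i}_{1,\widetilde I}$; if not, then $U_j^+(I)$ misses $I_{j,a}$. The sum of $c_I$ over the active intervals is $\lesssim\avg{\Psi}_{1,[a-11t_j,a+11t_j]}$.
\item If $I$ is not unstable at $(j,a)$, then $U_j(I)$, $U_j^+(I)$, $U_{j+1}(I)$, and $U_{j+1}^+(I)$ either all contain $I_{j,a}$ or all miss it. Moreover, $\sum_j|\{a:I\text{ is unstable at }(j,a)\}|\lesssim|I|$.
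\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because the sets obtained by removing from each $I$ all of its children are disjoint and have measure at least $|I|/2$. If $I$ is active, then $U_j(I)$ contains a dyadic interval $I'\subseteq[a-11t_j,a+11t_j]$ of length $t_j$. We have $I_{j,a}\subseteq\widetilde{I'}$, $\avg{\phi_i}_{1,\widetilde{I'}}\leq K\avg{\phi_i}_{1,\widetilde I}$, and $c_I\leq\avg\Psi_{1,I'}$, and distinct $I$ give distinct $I'$. This proves (ii). If $I$ is not unstable, then $U_j(I)$ and $U_{j+1}(I)$ either both contain or both miss $[a-20t_j,a+20t_j]$. Finally, each interval $I'$ that is $I$ or a child of $I$ contributes $O(\sum_{t_j\leq2|I'|}t_j)=O(|I'|)$ to the sum in (iii).
\end{proof}

\subsection{A convex function of positive operators}
For positive trace class operators $R,R'$ and a self-adjoint trace class operator $A$, put
\[
\Phi(R):=\tr\big(R-\log(1+R)\big),\qquad \mathfrak q_R(A):=\tr\big((1+R)^{-1}A(1+R)^{-1}A\big),
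\]
and $\gap(R,R'):=\frac12\Phi(R)+\frac12\Phi(R')-\Phi(\frac12(R+R'))$. Note that $\Phi(B^*B)=\Phi(BB^*)$.

\begin{lemma}\label{lem:Phi}
Let $P,R,R',R''$ be positive trace class operators.
\begin{enumerate}[(i)]
\item $\Phi$ is convex, and $0\leq\Phi(R+R')-\Phi(R)\leq\tr R'$.
\item If $R\leq CR'$ with $C\geq1$, then $\mathfrak q_{R'}\leq C^2\mathfrak q_R$.
\item $\gap(R,R')\gtrsim\mathfrak q_{(R+R')/2}(R-R')$.
\item $\gap\big(P+\frac12(R+R'),P+\frac12(R'+R'')\big)\leq2\gap(R,R')+2\gap(R',R'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first and second derivatives of $\Phi$ at $R$ in the direction $A$ are $\tr(R(1+R)^{-1}A)$ and $\mathfrak q_R(A)\geq0$, which gives (i). Part (ii) holds since $(1+R')^{-1}\leq C(1+R)^{-1}$ and $\tr(BAB'A)$ is increasing in $B,B'\geq0$. With $A:=\frac12(R'-R)$ and $R(s):=\frac12(R+R')+sA$, we have
\[
\gap(R,R')=\frac12\int_{-1}^1(1-|s|)\,\mathfrak q_{R(s)}(A)\dd s.
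\]
As $R(s)\leq2R(0)$, (iii) follows from (ii). Define $A'$ and $R'(s)$ in the same way from $R'$ and $R''$. By (ii) and the convexity of the quadratic form $\mathfrak q$,
\[
\mathfrak q_{P+(R(s)+R'(s))/2}\big(\tfrac12(A+A')\big)\leq2\mathfrak q_{R(s)}(A)+2\mathfrak q_{R'(s)}(A'),
\]
and integration gives (iv).
\end{proof}

\subsection{Kolmogorov's lemma}
We use the following form, see \cite[Exercise~1.4.14]{Gr14}. If each set $E$ with $0<\mu(E)<\infty$ has a subset $E'$ such that $\mu(E')\geq\frac12\mu(E)$ and $\int_{E'}|\phi|\dd\mu\leq C$, then $\|\phi\|_{L^{1,\infty}(\mu)}\leq2C$.

\section{Estimates for cyclic traces}\label{sec:trace}

\subsection{Setting and statements}
Let $\PP$ be the plane of points $p=(a,b,c)$ with $a+b+c=0$. Measure and dyadic squares in $\PP$ refer to the coordinates $(a,b)$. Fix $N\geq0$ and a disjoint family of dyadic subsquares of $Q_0:=[0,1)^2$, called stopping squares. For $0\leq j\leq N$, let $\Omega_j$ be $Q_0$ with the stopping squares of side at least $t_j$ removed, and put $\Omega_{N+1}:=\varnothing$. For functions $\Theta_j$ on $\PP$, we write
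\[
\mc I(\Theta):=\sum_{j=0}^N\int_{\Omega_j}\Theta_j(p)\dd p.
\]
No implicit constant depends on $N$ or on the stopping squares.

Let $X,Y,Z$ be $\sigma$-finite measure spaces, whose points we call vertices. Each vertex has a position in $\R$, which depends measurably on the vertex and is denoted by the same letter. Let $F_j(x,y)$, $G_j(y,z)$, and $H_j(z,x)$ be measurable kernels. The \emph{window} at $(j,p)$ consists of the vertices with $|x-a|,|y-b|,|z-c|\leq4t_j$, equipped with the given measures divided by $t_j$.

We call $(F,G,H)$ \emph{regular} if the following two conditions hold.
\begin{enumerate}[(R1)]
\item For $p\in\Omega_j$, the kernels $F_j,G_j,H_j$ have $L^2$ norms $\lesssim1$ in the window at $(j,p)$.
\item For $p\in\Omega_{j+1}$, the window at $(j+1,p)$ contains a set $\mc Z_j(p)$ of vertices such that, in this window, the kernels of index $j$ and $j+1$ agree on pairs that avoid $\mc Z_j(p)$, and their rows and columns through vertices of $\mc Z_j(p)$ have $L^2$ norms $\lesssim1$. The measure $e_j(p)$ of $\mc Z_j(p)$ in this window satisfies $\sum_j\int_{\Omega_{j+1}}e_j\lesssim1$.
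\end{enumerate}
Writing $t=t_j$, we want to estimate
\[
\lambda_j(p):=\iiint F_j(x,y)G_j(y,z)H_j(z,x)\,\kappa_t(x-a)\kappa_t(y-b)\kappa_t(z-c)\dd x\dd y\dd z.
\]

\begin{proposition}\label{prop:HS}
If $(F,G,H)$ is regular, then $\mc I(|\lambda|)\lesssim1$.
\end{proposition}

\begin{proposition}\label{prop:Schur}
Let $L\geq1$ and let $(L^{-1/2}F,G,H)$ be regular with $\mc Z_j(p)\subseteq X\cup Y$. Suppose that, for $p\in\Omega_j$, we have $|F_j|\leq L$ and
\[
\|F_j(x,\cdot)\|_{L^1}+\|F_j(\cdot,y)\|_{L^1}+\|G_j(y,\cdot)\|_{L^2}+\|H_j(\cdot,x)\|_{L^2}\lesssim1
\]
for all $x$ and $y$ in the window at $(j,p)$. Then $\mc I(|\lambda|)\lesssim L^\varepsilon$ for every $\varepsilon>0$.
\end{proposition}

\subsection{Telescoping}
Fix $j$ and drop it from the notation. Given densities $\alpha,\beta,\gamma$ on $\R$ and centers $(a,b,c)\in\R^3$, we weight the measures of $X,Y,Z$ by $\alpha(x-a)$, $\beta(y-b)$, $\gamma(z-c)$ and view $F,G,H$ as integral operators between the resulting $L^2$ spaces. For $\alpha=\beta=\gamma=\chi_t$ we have
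\[
\lambda(p)=\tr(m_XFm_YGm_ZH),
\]
where $m_X,m_Y,m_Z$ multiply by the signs of $x-a$, $y-b$, $z-c$.

Let $U$ be uniformly distributed on $\{\pm t/4\}$, and let $V$ be the sum of two independent copies of $U$. Almost everywhere, $\chi_t\leq2\theta_t$ and
\[
\chi_{t/2}(\cdot-U)=\chi_t+\sgn(U)\kappa_t,\quad\ \theta_t=\E\,\theta_{t/2}(\cdot-V),\quad\ \bar\chi_t:=\E\,\chi_t(\cdot-U)=\E\,\chi_{t/2}(\cdot+V).
\]
An \emph{energy} is a number $E[\alpha,\beta,\gamma](a,b,c)\geq0$ computed from the above operators. We abbreviate
\begin{align*}
E^0&:=E[\theta_t,\chi_t,\chi_t],&E^1&:=E[\theta_t,\chi_{t/2},\chi_t],\\
E^2&:=E[\theta_t,\chi_{t/2},\bar\chi_t],&E^3&:=E[\theta_{t/2},\chi_{t/2},\chi_{t/2}],
\end{align*}
and define, for $p\in\PP$,
\begin{align*}
\Delta_1E(p)&:=\E\,E^1(a,b+U,c)-E^0(p),\\
\Delta_2E(p)&:=E^2(p)-\E\,E^1(a,b,c+U),\\
\Delta_3E(p)&:=\E\,E^3(a+V,b,c-V)-E^2(p).
\end{align*}
All the weighted measures that occur here are dominated by a constant multiple of those of the window at $(j,p)$. Note that $E^3_j$ and $E^0_{j+1}$ use the same densities, with kernels of index $j$ and $j+1$ respectively.

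\begin{lemma}\label{lem:tele}
Suppose that the energies in these three formulas are $\lesssim B$ for $p\in\Omega_j$, as is $E^3_j(p)$, and that $|E_j^3-E_{j+1}^0|\lesssim Be_j$ on $\Omega_{j+1}$. Then $\mc I(\Delta_1E+\Delta_2E+\Delta_3E)\leq O(B)$.
\end{lemma}
\begin{proof}
The perimeter of $\Omega_j$ is at most that of $Q_0$ plus those of the stopping squares of side at least $t_j$. Hence $\sum_j|\Omega_j\mathbin{\triangle}(\Omega_j+t_j\xi)|\lesssim1$ for $\xi\in\PP$ with $|\xi|\lesssim1$. The vectors $(0,U,-U)$ and $(V,0,-V)$ lie in $\PP$, so the left-hand side equals $\mc I(E^3-E^0)+O(B)$. Finally,
\[
\mc I(E^3-E^0)\leq\sum_j\int_{\Omega_j\setminus\Omega_{j+1}}E_j^3+\sum_j\int_{\Omega_{j+1}}|E_j^3-E_{j+1}^0|\lesssim B.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:HS}}
Let $\tau>0$. With $\alpha=\beta=\gamma=\chi_t$, put
\[
\Pi:=(F^*F+GG^*)(\tau^2+F^*F+GG^*)^{-1}\quad\text{and}\quad D^Y_\tau:=\tr(\Pi m_Y\Pi m_Y),
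\]
and define $D^X_\tau$ and $D^Z_\tau$ cyclically. For $\sigma\in\{-1,0,1\}$, let $R_\sigma$ be the operator $GG^*$ formed with $\beta=\gamma=\chi_{t/2}$ and centers $b$ and $c+\sigma t/2$. Put
\[
\bar R:=\tfrac14(R_{-1}+2R_0+R_1),\qquad J_\tau:=\gap(\tau^{-2}R_{-1},\tau^{-2}R_0)+\gap(\tau^{-2}R_0,\tau^{-2}R_1).
\]

\begin{lemma}\label{lem:star}
If $(F,G,H)$ is regular, then $\mc I(J_\tau+D^X_\tau+D^Y_\tau+D^Z_\tau)\lesssim\tau^{-2}$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to treat $J_\tau$ and $D^Y_\tau$. We use the energies $\Phi(A^*A)=\Phi(AA^*)$, where either $A=\tau^{-1}G^*$ or $A\phi=\tau^{-1}(F\phi,G^*\phi)$. By Lemma~\ref{lem:Phi}(i), they are at most $\|A\|_2^2$, and deleting some rows or columns of $A$ changes them by at most the squared $L^2$ norm of the deleted part. Thus Lemma~\ref{lem:tele} applies with $B=\tau^{-2}$. The operator $AA^*$ depends linearly on $\beta$, and $A^*A$ depends linearly on the pair $(\alpha,\gamma)$.

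For the first energy, convexity gives $\Delta_1E\geq0$, and by definition $\Delta_2E+\Delta_3E=\frac12J_\tau$. This proves the bound for $J_\tau$.

For the second energy, convexity gives $\Delta_3E\geq0$, and Lemma~\ref{lem:Phi}(iv) gives $\Delta_2E\geq-2J_\tau$. Form $A$ with the densities of $E^0$. Replacing $\chi_t$ by $\chi_t\pm\kappa_t$ in $Y$ replaces $AA^*$ by $AA^*\pm Am_YA^*$. By Lemma~\ref{lem:Phi}(iii),
\[
\Delta_1E\gtrsim\mathfrak q_{AA^*}(Am_YA^*)=\tr(\Pi'm_Y\Pi'm_Y),\qquad\Pi':=A^*A(1+A^*A)^{-1}.
\]
Since $\chi_t\leq2\theta_t$ and $x\mapsto x/(1+x)$ is operator monotone, we have $\Pi\leq2\Pi'$. Therefore $\Delta_1E\gtrsim D^Y_\tau$, and the result follows.
\end{proof}

Let $\tau_\nu:=C_02^{-\nu}$ for $\nu\geq0$, where $C_0$ is a constant that exceeds all the norms of $F,G,H$ controlled by (R1). For an operator $A$, let $A_\nu$, $A_{\geq\nu}$, and $A_{>\nu}$ be the parts of its singular value decomposition with singular values in $(\tau_{\nu+1},\tau_\nu]$, $(0,\tau_\nu]$, and $(0,\tau_{\nu+1}]$.

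\begin{proof}[Proof of Proposition~\ref{prop:HS}]
Writing $[A,B,C]:=\tr(m_XAm_YBm_ZC)$, we have
\begin{equation}\label{eq:split}
\lambda=\sum_{\nu\geq0}\Big([F_\nu,G_{\geq\nu},H_{\geq\nu}]+[F_{>\nu},G_\nu,H_{\geq\nu}]+[F_{>\nu},G_{>\nu},H_\nu]\Big).
\end{equation}
Let $\pi$ and $\pi'$ be the orthogonal projections onto the ranges of $F_\nu^*$ and $F_\nu$. With $\tau=\tau_\nu$, operator monotonicity gives $\pi\leq5\Pi$ and $G_{\geq\nu}G_{\geq\nu}^*\leq2\tau_\nu^2\Pi$. Hence
\begin{equation}\label{eq:proj}
\|\pi m_YG_{\geq\nu}\|_2^2\lesssim\tau_\nu^2D^Y_{\tau_\nu}.
\end{equation}
The same holds with $G_{>\nu}$, and for any two adjacent operators in either order. Thus
\[
|[F_\nu,G_{\geq\nu},H_{\geq\nu}]|\leq\|F_\nu\|\,\|\pi m_YG_{\geq\nu}\|_2\|H_{\geq\nu}m_X\pi'\|_2\lesssim\tau_\nu^3(D^X_{\tau_\nu}+D^Y_{\tau_\nu}),
\]
and similarly for the other two terms. By Lemma~\ref{lem:star}, the $\nu$th summand of \eqref{eq:split} contributes $O(\tau_\nu)$ to $\mc I(|\lambda|)$.
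\end{proof}

\subsection{Proof of Proposition \ref{prop:Schur}}
We need the following square function estimate, in which the densities are $\alpha=\beta=\gamma=\chi_t$.

\begin{lemma}\label{lem:square}
Under the hypotheses of Proposition~\ref{prop:Schur},
\[
\mc I(\|Fm_YG\|_2^2)+\mc I(\|Hm_XF\|_2^2)\lesssim L^\varepsilon.
\]
\end{lemma}
\begin{proof}
The hypotheses are symmetric in $X$ and $Y$, so we only treat the first term. They remain true when $L$ increases, so we may assume that $L$ is large. By Schur's test, $\|F\|\lesssim1$ for all the densities that occur. Constants may depend on the indices $i$ and $k$ below.

Take $\alpha=\theta_t$ and $\gamma=\chi_t$. Let $S[\beta]$ and $W[\beta]$ be the operators $FF^*$ and $FG$, which depend linearly on the density $\beta$ and therefore make sense for signed $\beta$. Put $S:=S[\chi_t]$, $W:=W[\chi_t]$, and $\delta:=\sgn(U)\kappa_t$.

Next, take $\beta=\chi_{t/2}$. Let $P$ and $R$ be the random operators $F^*F$ and $GG^*$ formed with $\theta_{t/2}$ centered at $a+V$ and $\chi_{t/2}$ centered at $c-V$. Then $R\in\{R_{-1},R_0,R_1\}$ and $\E R=\bar R$. Put $\bar P:=\E P$. For $i\geq1$, define
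\[
d_1:=W[\delta],\qquad d_{2i+1}:=S[\delta]S^{i-1}W,\qquad d_{2i}:=(P-\bar P)\bar P^{i-1}\bar R^{1/2},
\]
and $A_i:=\mc I(\E\|d_i\|_2^2)<\infty$. Put $A_0:=(\log L)^2$. Since $\chi_t\leq2\theta_t$, it suffices to bound $A_1$.

\smallskip
\emph{Step 1: a crude bound.} The energy $E=\tr(F^*F)^2$ is at most $\|F\|^2\|F\|_2^2\lesssim L$. It is an integral over cycles of length four, and passing from index $j$ to $j+1$ only affects cycles through $\mc Z_j(p)$. Bound one factor by $L$, fix a vertex in $\mc Z_j(p)$, and integrate out the other vertices using the row and column sums. This gives $|E^3_j-E^0_{j+1}|\lesssim Le_j$. As
\[
\Delta_1E=\E\|S[\delta]\|_2^2,\qquad\Delta_2E=0,\qquad\Delta_3E=\E\|P-\bar P\|_2^2,
\]
Lemma~\ref{lem:tele} yields
\begin{equation}\label{eq:crude}
\mc I(\E\|P-\bar P\|_2^2)\lesssim L\qquad\text{and}\qquad A_i\lesssim L\quad(i\geq2).
\end{equation}

\emph{Step 2: a mixed term.} For $k\geq1$, put $B:=P^k-\bar P^k$ and $\Gamma:=R-\bar R$. We claim that
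\begin{equation}\label{eq:mixed}
\mc I(\E|\tr(B\Gamma)|)\lesssim1+\sum_{i=1}^k(A_0A_{2i})^{1/2}.
\end{equation}
Since $B=\sum_{i=1}^kP^{k-i}(P-\bar P)\bar P^{i-1}$, we have
\[
\|B\bar R^{1/2}\|_2\lesssim\sum_{i=1}^k\|d_{2i}\|_2\qquad\text{and}\qquad\|B\|_2\lesssim\|P-\bar P\|_2.
\]
Let $\pi_\nu$ and $\pi_{\geq\nu}$ be the spectral projections of $\bar R$ for $(\tau_{\nu+1}^2,\tau_\nu^2]$ and $[0,\tau_\nu^2]$. The operator $\Gamma$ is a bounded linear combination of $R_{1}-R_0$ and $R_{-1}-R_0$, and $R_0+R_{\pm1}\leq4\bar R$. By Lemma~\ref{lem:Phi}(ii) and (iii),
\[
\|\pi_{\geq\nu}\Gamma\pi_{\geq\nu}\|_2^2\leq4\tau_\nu^4\,\mathfrak q_{\tau_\nu^{-2}\bar R}(\tau_\nu^{-2}\Gamma)\lesssim\tau_\nu^4J_{\tau_\nu}.
\]
Let $\nu_1\lesssim\log L$ be minimal with $\tau_{\nu_1}\leq L^{-1/2}$, and write
\[
\Gamma=\sum_{\nu<\nu_1}\big(\pi_\nu\Gamma\pi_{\geq\nu}+\pi_{\geq\nu+1}\Gamma\pi_\nu\big)+\pi_{\geq\nu_1}\Gamma\pi_{\geq\nu_1}.
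\]
As $B$ is self-adjoint and $\|B\pi_\nu\|_2\leq2\tau_\nu^{-1}\|B\bar R^{1/2}\|_2$, we obtain
\[
|\tr(B\Gamma)|\lesssim\|B\bar R^{1/2}\|_2\sum_{\nu<\nu_1}\tau_\nu J_{\tau_\nu}^{1/2}+\|B\|_2\,\tau_{\nu_1}^2J_{\tau_{\nu_1}}^{1/2}.
\]
The Cauchy--Schwarz inequality, Lemma~\ref{lem:star}, and \eqref{eq:crude} now give \eqref{eq:mixed}.

\smallskip
\emph{Step 3: a recursion.} For $k\geq1$, consider the energy $E=\tr(G^*(F^*F)^kG)\lesssim1$. It is an integral over closed walks $z,y_0,x_1,y_1,\ldots,x_k,y_k,z$. The integral of $|G(y_0,z)G(y_k,z)|$ over $z$ is $\lesssim1$, and the remaining path is handled by the row and column sums as in Step 1. Thus $|E_j^3-E_{j+1}^0|\lesssim e_j$, and Lemma~\ref{lem:tele} applies with the constant bound $1$. Since $E$ is linear in $\gamma$, we have $\Delta_2E=0$.

To compute $\Delta_1E$, write $E=\tr(W[\beta]^*S[\beta]^{k-1}W[\beta])$, substitute $\beta=\chi_t+\delta$, and expand the $k+1$ factors. Terms with exactly one $\delta$ have mean zero. Group the terms with at least two according to the position $i$ of the first $\delta$ from the left and the position $i'$ of the first $\delta$ from the right. This gives
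\[
\Delta_1E=\sum_{\substack{i,i'\geq1\\ i+i'\leq k+1}}\E\tr\big(d_{2i-1}^*S[\chi_t+\delta]^{k+1-i-i'}d_{2i'-1}\big).
\]
In the same way, expanding $P=\bar P+(P-\bar P)$ and using $\E\Gamma=0$,
\[
\Delta_3E=\E\tr(P^kR)-\tr(\bar P^k\bar R)=\sum_{\substack{i,i'\geq1\\ i+i'\leq k}}\E\tr\big(d_{2i}^*P^{k-i-i'}d_{2i'}\big)+\E\tr(B\Gamma).
\]
Exactly one term in these two sums pairs $d_k$ with $d_k$, and it equals $\E\|d_k\|_2^2$. Every other term is $\lesssim\E\|d_n\|_2\|d_{n'}\|_2$ with $n+n'\leq2k$. By Lemma~\ref{lem:tele} and \eqref{eq:mixed},
\begin{equation}\label{eq:rec}
A_k\lesssim\sum_{\substack{n,n'\geq0,\ n+n'\leq2k\\(n,n')\neq(k,k)}}(A_nA_{n'})^{1/2}.
\end{equation}

\emph{Step 4: a maximum principle.} Let $k_0:=\lceil\varepsilon^{-2}\rceil$ and
\[
\mc A:=\max_{0\leq n\leq2k_0}\frac{A_n}{A_0L^{\varepsilon\sqrt n}}\in[1,\infty).
\]
There is $c=c(\varepsilon)>0$ such that $\frac\varepsilon2(\sqrt n+\sqrt{n'})\leq\varepsilon\sqrt k-c$ for all $1\leq k\leq k_0$ and all pairs $(n,n')$ in \eqref{eq:rec}. If the maximum were attained at such a $k$, then \eqref{eq:rec} would give $\mc A\lesssim L^{-c}\mc A$, which is false for large $L$. Hence it is attained at $n=0$ or at some $n>k_0$, and \eqref{eq:crude} shows that $\mc A\lesssim1$. Thus $A_1\lesssim L^\varepsilon(\log L)^2$. As $\varepsilon$ is arbitrary, the lemma follows.
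\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Schur}]
Apply \eqref{eq:split} to the regular triple $(F',G,H)$, where $F':=L^{-1/2}F$. Schur's test gives $\|F'\|\leq C_1L^{-1/2}$. By the proof of Proposition~\ref{prop:HS}, the summands with $\tau_{\nu+1}\leq C_1L^{-1/2}$ contribute $O(L^{-1/2})$ in total.

For the remaining $O(1+\log L)$ values of $\nu$, we have $F'_\nu=0$ and $F'_{>\nu}=F'$. Let $\pi$ be the projection onto the range of $G_\nu^*$, so that $G_\nu=G\pi$. By \eqref{eq:proj} at the vertex set $Z$,
\[
|[F',G_\nu,H_{\geq\nu}]|\leq\|F'm_YG\|_2\|\pi m_ZH_{\geq\nu}\|_2\lesssim L^{-1/2}\|Fm_YG\|_2\,\tau_\nu(D^Z_{\tau_\nu})^{1/2}.
\]
The term $[F',G_{>\nu},H_\nu]$ satisfies the same bound with $\|Hm_XF\|_2$ in place of $\|Fm_YG\|_2$. By Lemmas~\ref{lem:star} and~\ref{lem:square}, each such $\nu$ contributes $O(L^{-1/2+\varepsilon/2})$. Summing and multiplying by $L^{1/2}$ completes the proof.
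\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Reduction to a local estimate}
Identify $\PP$ with $\R^2$ through $(u,v)=(-c,-a)$, so that $u+v=b$. Put
\[
F(x,y):=f(x+y,-x),\qquad G(y,z):=g(-z,y+z),\qquad H(z,x):=h(-z,-x).
\]
Then
\begin{equation}\label{eq:form}
\int_{\R^2}T(f,g)h=\iiint_{\rho_0<|x+y+z|<\rho_1}\frac{F(x,y)G(y,z)H(z,x)}{x+y+z}\dd x\dd y\dd z.
\end{equation}
For fixed $y$, the functions $x\mapsto F(x,y)$ and $x\mapsto G(y,-x-y)$ are the restrictions of $f$ and $g$ to the line $u+v=y$.

For $t>0$, let $\lambda(p,t)$ be defined as $\lambda_j(p)$ in Section~\ref{sec:trace}, with the kernels $F,G,H$ and $X=Y=Z=\R$. For a dyadic square $Q\subseteq\PP$ of side $\ell(Q)$, let $Q^*$ be the concentric square in the $(u,v)$-plane of side $100\ell(Q)$, and put
\[
\Lambda(Q):=\big\langle M_{\vec r}(f\ind_{Q^*},g\ind_{Q^*})\big\rangle_{1,Q^*}\avg h_{s,Q^*}|Q|.
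\]

\begin{proposition}\label{prop:local}
Each dyadic square $Q$ contains disjoint dyadic squares, of total measure at most $\frac12|Q|$, such that
\[
\sum_{Q'}\int_{Q'}|\lambda(p,\ell(Q'))|\dd p\lesssim\Lambda(Q),
\]
where $Q'$ runs over the dyadic subsquares of $Q$ that are not contained in any of them.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Denote the supremum in the theorem by $\mc M$. Multiplying $h$ by a unimodular function, we see that it suffices to bound \eqref{eq:form} by $\mc M$. Iterating Proposition~\ref{prop:local} from the dyadic squares of a fixed large side gives
\[
\sum_{j\in\mathbf Z}\int_\PP|\lambda(p,t_j)|\dd p\lesssim\mc M.
\]
By dilation, the same holds with $\sigma t_j$ in place of $t_j$ for $1\leq\sigma<2$. Hence
\begin{equation}\label{eq:cont}
\int_0^\infty\int_\PP|\lambda(p,t)|\dd p\,\frac{\mathrm dt}t\lesssim\mc M.
\end{equation}

We have $\int_\PP\lambda(p,t)\dd p=\iiint FGH\,k_t(x+y+z)$, where $k_t:=\kappa_t*\kappa_t*\kappa_t$ is odd, bounded by $1/t$, and supported in $[-2t,2t]$. With $\phi(x):=(\frac12-|x|)_+$, we have $\kappa_1=-\phi'$, so
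\[
\int_0^\infty k_1=(\phi*\phi*\phi)''(0)=2(\phi*\phi)(\tfrac12)-2(\phi*\phi)(0)=-\tfrac18.
\]
Since $\int_{\rho_0}^{\rho_1}k_t(x)\frac{\mathrm dt}t=\frac1x\int_{|x|/\rho_1}^{|x|/\rho_0}k_1$, it follows that
\[
\Big|\frac{\ind_{\{\rho_0<|x|<\rho_1\}}}x+8\int_{\rho_0}^{\rho_1}k_t(x)\frac{\mathrm dt}t\Big|\lesssim\sum_{i=0}^1\rho_i^{-1}\ind_{\{|x|\leq2\rho_i\}}.
\]
In view of \eqref{eq:cont}, it remains to bound $\rho^{-1}\iiint_{|x+y+z|\leq2\rho}|FGH|$ for $\rho>0$. Restrict $(x,y)$ to a dyadic square $Q$ with $\rho\leq\ell(Q)<2\rho$. For fixed $y$, apply H\"older's inequality in $(x,z)$, with $H\in L^s$ and $FG\in L^{s'}$. Admissibility implies $s'\leq r_1,r_2$, so integration in $y$ gives the bound $\Lambda(Q)$. The squares $Q^*$ of a fixed size form a sparse collection, which finishes the proof.
\end{proof}

The rest of this section proves Proposition~\ref{prop:local}. By translation and dilation, we take $Q=Q_0$. We may assume that $f,g,h$ are supported in $Q_0^*$ and that $\Lambda(Q_0)\neq0$, since otherwise all terms vanish. We view $\Psi:=M_{\vec r}(f,g)\ind_{Q_0^*}$ as a function of $(a,b)$ and normalize
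\[
\avg\Psi_{1,Q_0^*}=\avg h_{s,Q_0^*}=1.
\]
Put $\omega_0(\zeta):=\zeta\ind_{\{|\zeta|\leq1\}}$ and $\omega_k(\zeta):=2^{-k}\zeta\ind_{\{2^{k-1}<|\zeta|\leq2^k\}}$ for $k\geq1$. Then
\begin{equation}\label{eq:levels}
\zeta=\sum_{k\geq0}2^k\omega_k(\zeta),\qquad|\omega_k(\zeta)|\leq1,\qquad|\omega_k(\zeta)|\lesssim2^{-kr}(1+|\zeta|^r)
\end{equation}
for each fixed $r>0$. For $k,l,n\geq0$, we abbreviate
\[
\delta_1:=2^{-kr_1},\qquad\delta_2:=2^{-lr_2},\qquad\delta_3:=2^{-ns}.
\]

\subsection{Decomposition of the columns}
For $|y|\leq20$, let $\mc F_y$ be the stopping family of Section~\ref{sub:dyadic} for the functions $|F(\cdot,y)|^{r_1}$ and $|G(y,-\cdot-y)|^{r_2}$. For $I\in\mc F_y$, put
\[
\alpha_{y,I}:=\avg{F(\cdot,y)}_{r_1,\widetilde I},\qquad\beta_{y,I}:=\avg{G(y,-\cdot-y)}_{r_2,\widetilde I},\qquad c_{y,I}:=\alpha_{y,I}\beta_{y,I}.
\]
Note that $c_{y,I}\leq\inf_I\Psi(\cdot,y)$. Let $Y$ be the set of pairs $(y,I)$ with $c_{y,I}>0$. The position of $(y,I)$ is $y$, and the measure of $Y$ is $c_{y,I}\dd y$ times counting measure in $I$. Define
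\begin{align*}
F_j^k(x,(y,I))&:=\omega_k\big(F(x,y)/\alpha_{y,I}\big)\ind_{U_j(I)}(x),\\
G_j^l((y,I),z)&:=\omega_l\big(G(y,z)/\beta_{y,I}\big)\ind_{U_j^+(I)}(-y-z),
\end{align*}
and $H^n:=\omega_n(H)$. Let $\lambda^{k,l,n}_j$ be the corresponding trace, with $X=Z=\R$. The integrand of $\lambda(p,t_j)$ is supported where $|x+y+z|\leq\frac32t_j$, and there $x\in U_j(I)$ implies $-y-z\in U_j^+(I)$. By Lemma~\ref{lem:stop}(i),
\begin{equation}\label{eq:dec}
\lambda(p,t_j)=\sum_{k,l,n\geq0}2^{k+l+n}\lambda_j^{k,l,n}(p),\qquad p\in Q_0.
\end{equation}

To control the row sums of $F_j^k$, define
\[
\Gamma_k(x,y):=\delta_1^{-1}\sum_{I:\,(y,I)\in Y}c_{y,I}\big|\omega_k\big(F(x,y)/\alpha_{y,I}\big)\big|\ind_{\widetilde I}(x).
\]
By \eqref{eq:levels} and Lemma~\ref{lem:stop}(i), $\iint\Gamma_k\lesssim\int\Psi\lesssim1$. For $|x|,|y|\leq20$, put
\[
\Psi_k(x,y):=\min\big(\delta_1^{-1},\,1+M(\Gamma_k(x,\cdot))(y)\big),
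\]
and put $\Psi_k:=0$ elsewhere. The weak-type $(1,1)$ bound in the variable $y$ gives $\iint\Psi_k\lesssim1+k$. Define $\Gamma_l'(y,z)$ and $\Psi_l'(y,z)$ in the same way from $G$, using $\delta_2$, $\beta_{y,I}$, and $\ind_{\widetilde I}(-y-z)$. We view $\Psi_k$ and $\Psi_l'$ as functions on $\PP$.

Our stopping squares are the maximal dyadic subsquares of $Q_0$ contained in
\[
\{M\Psi>K_0\}\cup\{M(|h|^s)>K_0\}\cup\bigcup_{k\geq0}\{M(\Psi_k+\Psi_k')>K_0(1+k)^3\}.
\]
For a large constant $K_0$, this set has measure at most $\frac12$. Fix $N$ and use the notation $\Omega_j$, $\mc I$ of Section~\ref{sec:trace}. For $p\in\Omega_j$, on any square centered at $p$ of side comparable to $t_j$, the averages of $\Psi$ and $|h|^s$ are $\lesssim1$, and those of $\Psi_k$ and $\Psi_k'$ are $\lesssim(1+k)^3$.

Lemma~\ref{lem:stop}(ii) and \eqref{eq:levels} now give the following facts in the window at $(j,p)$, where $p\in\Omega_j$.
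\begin{enumerate}[(a)]
\item The vertices $(y,I)$ with $I$ active at $(j,a)$ have total measure $\lesssim1$, and $F_j^k$ and $G_j^l$ vanish at all other vertices of $Y$.
\item At each vertex of $Y$, the $L^1$ norms of $F_j^k$ and $G_j^l$ in the other variable are $\lesssim\delta_1$ and $\lesssim\delta_2$. The same bounds hold for the squared $L^2$ norms.
\item The squared $L^2$ norm of $H^n$ is $\lesssim\delta_3$.
\end{enumerate}
Let $\mc Z_j(p)$ consist of the vertices $(y,I)$ in the window at $(j+1,p)$ with $I$ unstable at $(j,a)$. By Lemma~\ref{lem:stop}(iii), the kernels of index $j$ and $j+1$ agree in this window away from $\mc Z_j(p)$. Integrating first in $b$ and then in $a$, we obtain
\begin{equation}\label{eq:unstable}
\sum_j\int_{\Omega_{j+1}}e_j\lesssim\int\sum_{I\in\mc F_y}c_{y,I}|I|\dd y\lesssim\int\Psi\lesssim1.
\end{equation}
Thus $(\delta_1^{-1/2}F^k,\delta_2^{-1/2}G^l,\delta_3^{-1/2}H^n)$ is regular, and Proposition~\ref{prop:HS} gives
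\begin{equation}\label{eq:est1}
\mc I(|\lambda^{k,l,n}|)\lesssim(\delta_1\delta_2\delta_3)^{1/2}.
\end{equation}

\subsection{Decomposition of the rows}
Put $L:=\delta_1^{-1}$. By (b), the kernel $LF_j^k$ has bounded column sums. By (a) and the definition of $\Gamma_k$, its row sum at $x$ in the window at $(j,p)$ is
\begin{equation}\label{eq:rowsum}
\lesssim\min\big(L,\avg{\Gamma_k(x,\cdot)}_{1,[b-4t_j,b+4t_j]}\big).
\end{equation}
We normalize the row sums by changing the measure on the rows. For $|x|\leq20$, let $\mc F'_x$ be the stopping family for the single function $1+\Gamma_k(x,\cdot)$. For $J\in\mc F_x'$, put
\[
c'_{x,J}:=\min\big(L,\avg{1+\Gamma_k(x,\cdot)}_{1,\widetilde J}\big),\qquad\text{so that}\qquad1\leq c'_{x,J}\leq\inf_J\Psi_k(x,\cdot).
\]
Let $X$ be the set of pairs $(x,J)$, with position $x$ and with measure $(1+k)^{-3}c'_{x,J}\dd x$ times counting measure in $J$. Define
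\begin{align*}
\widehat F_j((x,J),(y,I))&:=\frac L{c'_{x,J}}F_j^k(x,(y,I))\ind_{U_j(J)}(y),\\
\widehat H_j(z,(x,J))&:=H^n(z,x)\ind_{U_j^+(J)}(-x-z),
\end{align*}
and $\widehat G_j:=\delta_2^{-1/2}G_j^l$. As in \eqref{eq:dec}, the trace of $(\widehat F,\widehat G,\widehat H)$ equals $(1+k)^{-3}\delta_1^{-1}\delta_2^{-1/2}\lambda^{k,l,n}$ on $Q_0$.

We check the hypotheses of Proposition~\ref{prop:Schur} in the window at $(j,p)$, $p\in\Omega_j$. Clearly $|\widehat F_j|\leq L$ and $|\widehat H_j|\leq1$. The column sums of $\widehat F_j$ are $\lesssim1$ by (b), since the sets $U_j(J)$ are disjoint. The $L^2$ norms of $\widehat G_j((y,I),\cdot)$ are $\lesssim1$ by (b). If $J$ is active at $(j,b)$, then \eqref{eq:rowsum} is $\lesssim c'_{x,J}$ by Lemma~\ref{lem:stop}(ii), and otherwise $\widehat F_j$ and $\widehat H_j$ vanish at $(x,J)$. Hence the row sums of $\widehat F_j$ are $\lesssim1$.

By Lemma~\ref{lem:stop}(ii) and the bound for the averages of $\Psi_k$, the active vertices of $X$ have total measure $\lesssim1$. Together with (a), this gives (R1) for $(L^{-1/2}\widehat F,\widehat G,\widehat H)$. For (R2), we add to $\mc Z_j(p)$ the vertices $(x,J)$ with $J$ unstable at $(j,b)$. As in \eqref{eq:unstable}, their total contribution is $\lesssim(1+k)^{-3}\iint\Psi_k\lesssim1$. The required $L^2$ bounds for rows and columns follow from the bounds above.

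Proposition~\ref{prop:Schur} therefore gives the first of the estimates
\begin{equation}\label{eq:est2}
\mc I(|\lambda^{k,l,n}|)\lesssim\delta_1^{1-\varepsilon}\delta_2^{1/2}\qquad\text{and}\qquad\mc I(|\lambda^{k,l,n}|)\lesssim\delta_1^{1/2}\delta_2^{1-\varepsilon}.
\end{equation}
For the second, interchange $x$ and $z$ and the roles of $F^k$ and $G^l$. The argument only used (a), (b), \eqref{eq:unstable}, and \eqref{eq:rowsum}. The first three are symmetric, and the analogue of \eqref{eq:rowsum} holds with $\Gamma_l'$ because $U_j^+(I)\subseteq\widetilde I$.

\subsection{Proof of Proposition \ref{prop:local}}
Choose $\vartheta_1>\frac1{r_1}$, $\vartheta_2>\frac1{r_2}$, and $\vartheta_3>\frac1s$ with sum $\frac32$. The numbers $2\vartheta_1-1$, $2\vartheta_2-1$, and $2\vartheta_3$ are positive and add up to $1$. Taking the geometric mean of the two bounds in \eqref{eq:est2} and the bound \eqref{eq:est1} with these exponents, we obtain
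\[
\mc I(|\lambda^{k,l,n}|)\lesssim\delta_1^{\vartheta_1-\varepsilon}\delta_2^{\vartheta_2-\varepsilon}\delta_3^{\vartheta_3}.
\]
For small $\varepsilon$, the right-hand side multiplied by $2^{k+l+n}$ is summable over $k,l,n\geq0$. By \eqref{eq:dec},
\[
\sum_{j=0}^N\int_{\Omega_j}|\lambda(p,t_j)|\dd p\lesssim1.
\]
Letting $N\to\infty$ proves the proposition.\qed

\section{Proof of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:AC}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $\Psi:=M_{\vec r}(f,g)$. We use the following result from \cite[Section~2]{Ni19}: if $r_1<q$ and $r_2<q'$, then the one-dimensional operator $M_{\vec r}$ satisfies $\|M_{\vec r}(\phi,\psi)w\|_{L^1}\leq C\|\phi w_1\|_{L^q}\|\psi w_2\|_{L^{q'}}$, where $C$ is controlled by the inner supremum in \eqref{eq:Ap}. Applying this on almost every line and using H\"older's inequality across the lines gives
\[
\int_{\R^2}\Psi w\lesssim_{\vec w}\|fw_1\|_{L^q(\R^2)}\|gw_2\|_{L^{q'}(\R^2)}.
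\]
It thus suffices to bound both weak norms by a constant when $\int\Psi w\leq1$. We follow the standard argument for sparse forms, compare \cite{FN19,NSS24}, and allow constants to depend on $w$.

For the first norm, put $\mathrm d\mu:=w\dd u\dd v$ and $\phi:=\Psi$. For the second, let $\mu$ be Lebesgue measure and put $\phi:=\Psi w$. In both cases, $\mu$ is doubling and $\|\phi\|_{L^1(\mu)}\leq1$. Given $E$ with $0<\mu(E)<\infty$, put
\[
E':=E\setminus\{M^\mu\phi>C/\mu(E)\},
\]
where $C$ is so large that $\mu(E')\geq\frac12\mu(E)$. By Kolmogorov's lemma, we must show that $\int_{E'}|T(f,g)|w\lesssim1$.

Choose $s_0<s$ such that $(r_1,r_2,s_0)$ is admissible. Since $\avg w_{s,Q}\lesssim\inf_Qw$, H\"older's inequality gives $\vartheta>0$ such that, in both cases,
\[
\avg{w\ind_{E'}}_{s_0,Q}\lesssim\big(\avg{\ind_{E'}}^\mu_{1,Q}\big)^\vartheta\inf_Qw.
\]
Moreover, $\avg\Psi_{1,Q}|Q|\inf_Qw\leq\avg\phi^\mu_{1,Q}\mu(Q)$, and $\mu(Q)\lesssim\mu(E_Q)$ for $Q$ in a sparse collection. Only squares that meet $E'$ contribute, and for these $\avg\phi^\mu_{1,Q}\leq C/\mu(E)$. By Theorem~\ref{thm:B} and monotone convergence,
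\[
\int_{E'}|T(f,g)|w\lesssim\int\min\big(M^\mu\phi,\,C/\mu(E)\big)(M^\mu\ind_E)^\vartheta\dd\mu.
\]
Choose $r>1$ with $r'\vartheta>1$. By the maximal theorem, the first factor has $L^r(\mu)$ norm $\lesssim\mu(E)^{-1/r'}$ and the second has $L^{r'}(\mu)$ norm $\lesssim\mu(E)^{1/r'}$. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose an admissible triple with $r_1<q$ and $r_2<q'$, and take $w_1=w_2=1$ in Theorem~\ref{thm:C}. This gives \eqref{eq:weak} for $f,g\in L_0^\infty(\R^2)$. The general case follows by density, as each truncation of $T$ is continuous from $L^q\times L^{q'}$ to $L^1$.
\end{proof}

\appendix
\section{Concluding remarks}\label{app}

We first justify the limitations stated in the introduction, taking $\rho_0$ small and $\rho_1$ large. Let $\phi:=\ind_{[0,\varepsilon]}$ and $\psi:=\ind_{[-1,1]}$, and put
\[
f(u,v):=\phi(u+v)\psi(v),\qquad g(u,v):=\phi(u+v)\psi(u).
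\]
Then $\|f\|_{L^{p_1}}\|g\|_{L^{p_2}}\eqsim\varepsilon^{1/p}$, while $|T(f,g)|\eqsim\varepsilon/|u+v|$ on the part of $[-1,1]^2$ where $|u+v|\geq2\varepsilon$. Hence $T$ is not of weak type for $p<1$ and not of strong type for $p=1$. For $h:=\ind_{[1/2,1]^2}$, we have $\int|T(f,g)|h\eqsim\varepsilon$, and only squares of side $\gtrsim1$ contribute to \eqref{eq:classical}. If $\frac1{r_1}+\frac1{r_2}>1$, then that form is $O(\varepsilon^{1/r_1+1/r_2})$, so it cannot dominate $T$.

Next, take $f(u,v)=\phi(u)\psi(v)$ with a general $\phi$, and $g(u,v)=e^{i\xi(u)v}$ with $\xi$ measurable. For $|v|\leq1$,
\[
|T(f,g)(u,v)|=\Big|\int\phi(u+t)e^{i\xi(u)t}\,\frac{\mathrm dt}t\Big|.
\]
Thus \eqref{eq:weak} with $q=1$ would make Carleson's operator of weak type $(1,1)$, contradicting Kolmogorov's example of a divergent Fourier series. The case $q=\infty$ is symmetric.

Finally, Theorem~\ref{thm:B} also implies \eqref{eq:strong} for $1<p_1,p_2,p<\infty$. By the cyclic symmetry of \eqref{eq:form}, we may assume that $p'\geq p_1,p_2$. There is then an admissible triple with $r_1<p_1$, $r_2<p_2$, and $s<p'$, and the sparse form is $\lesssim\|M_{\vec r}(f,g)\|_{L^p}\|h\|_{L^{p'}}$.

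\begin{thebibliography}{OAI26b}

\bibitem[Be12]{Be12} F.~Bernicot. Fiber-wise Calder\'on--Zygmund decomposition and application to a bi-dimensional paraproduct. \emph{Illinois J. Math.} 56, 2012.

\bibitem[CDO18]{CDO18} A.~Culiuc, F.~Di~Plinio, and Y.~Ou. Domination of multilinear singular integrals by positive sparse forms. \emph{J. Lond. Math. Soc.} 98, 2018.

\bibitem[Du17]{Du17} P.~Durcik. $L^p$ estimates for a singular entangled quadrilinear form. \emph{Trans. Amer. Math. Soc.} 369, 2017.

\bibitem[DKT19]{DKT19} P.~Durcik, V.~Kova\v{c}, and C.~Thiele. Power-type cancellation for the simplex Hilbert transform. \emph{J. Anal. Math.} 139, 2019.

\bibitem[FN19]{FN19} D.~Frey and Z.~Nieraeth. Weak and strong type $A_1$--$A_\infty$ estimates for sparsely dominated operators. \emph{J. Geom. Anal.} 29, 2019.

\bibitem[Gr14]{Gr14} L.~Grafakos. \emph{Classical Fourier Analysis}. Third edition, Springer, 2014.

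\bibitem[Ko12]{Ko12} V.~Kova\v{c}. Boundedness of the twisted paraproduct. \emph{Rev. Mat. Iberoam.} 28, 2012.

\bibitem[KTZ15]{KTZ15} V.~Kova\v{c}, C.~Thiele, and P.~Zorin-Kranich. Dyadic triangular Hilbert transform of two general functions and one not too general function. \emph{Forum Math. Sigma} 3, 2015.

\bibitem[LT97]{LT97} M.~Lacey and C.~Thiele. $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$. \emph{Ann. of Math.} 146, 1997.

\bibitem[Ni19]{Ni19} Z.~Nieraeth. Quantitative estimates and extrapolation for multilinear weight classes. \emph{Math. Ann.} 375, 2019.

\bibitem[NSS24]{NSS24} Z.~Nieraeth, C.~B.~Stockdale, and B.~Sweeting. Weighted weak-type bounds for multilinear singular integrals. arXiv:2401.15725, 2024.

\bibitem[OAI26a]{OAI26a} OpenAI. The maximal triangular Hilbert transform at the symmetric point. Preprint, \texttt{github.com/openai/math}, 2026.

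\bibitem[OAI26b]{OAI26b} OpenAI. An $L^3$ bound for the dyadic triangular Hilbert form. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Th02]{Th02} C.~Thiele. A uniform estimate. \emph{Ann. of Math.} 156, 2002.

\bibitem[Zo17]{Zo17} P.~Zorin-Kranich. Cancellation for the simplex Hilbert transform. \emph{Math. Res. Lett.} 24, 2017.

\end{thebibliography}

\end{document}
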